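\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\rd}{{\,\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fS}{\mathfrak S}
\newcommand{\inn}{{\rm in}}
\newcommand{\out}{{\rm out}}
\newcommand{\Ve}{V_{\rm eff}}
\newcommand{\jd}{\langle\partial\rangle}

\begin{document}

\title[The Landau Hamiltonian with slowly decaying potentials]{Absolutely continuous spectrum of the three-dimensional Landau Hamiltonian with $L^p$ potentials: the sharp range}
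\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the locally subcritical spaces $L^p_zL^r_x$, with $z$ the direction of the magnetic field, in which every real potential preserves the absolutely continuous spectrum of the three-dimensional Landau Hamiltonian. The condition is $p\le2$ and $1/p+1/r\ge1$. When it fails, a generic potential leaves no absolutely continuous spectrum at all. When it holds and $p<2$, we construct complete modified wave operators.
\end{abstract}

\maketitle

\section{Introduction}
A spinless particle in $\R^3$ subject to the magnetic field $B=(0,0,1)$ is described by
\begin{equation}
H_0=H_{0,\perp}-\partial_z^2,\qquad H_{0,\perp}=\Big(-\I\partial_1+\frac{x_2}2\Big)^2+\Big(-\I\partial_2-\frac{x_1}2\Big)^2,
\end{equation}
where $(x,z)\in\R^2\times\R$. The Landau levels $\lambda_j=2j+1$, $j\in\N_0$, are infinitely degenerate eigenvalues of $H_{0,\perp}$. Hence $H_0$ has absolutely continuous (a.c.) spectrum $[1,\infty)$ of infinite multiplicity. We ask whether this survives for $H=H_0+V$ when only a Lebesgue norm of $V$ is known. Let $\cV_{p,r}$ be the space of real functions with
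\[
\|V\|_{p,r}:=\|v\|_{L^p(\R)}<\infty,\qquad v(z):=\|V(\cdot,z)\|_{L^r(\R^2)}.
\]
Throughout the paper we assume
\begin{equation}\label{subcritical}
1\le p,r<\infty,\qquad \frac1p+\frac2r<2.
\end{equation}
This restricts the local singularities so that $V$ is relatively form compact. In particular $\sigma_{\rm ess}(H)=[1,\infty)$.

Scattering theory for $H$ goes back to Avron, Herbst and Simon \cite{AHS}. It is well developed for short-range potentials and for long-range potentials with decaying derivatives, see \cite{Laba,GL}. The mixed Lebesgue scale was used by Cuenin \cite{Cuenin}, who obtained a limiting absorption principle for small potentials in $\cV_{1,r}\cap\cV_{r,r}$, $r>3/2$. We know of no result for general rough potentials that are not integrable along the field.

For $-\partial_z^2+V$ on the line the picture is complete. The a.c.\ spectrum is preserved if $V\in L^2$ (Deift and Killip \cite{DK}), modified wave operators exist if $V\in L^p$ with $p<2$ (Christ and Kiselev \cite{CK1,CK2}), and the a.c.\ spectrum can disappear if $p>2$ \cite{KU}. The $L^2$ theorem has been extended to finite matrices \cite{MV} and to energies below the second threshold of a strip \cite{Denisov}. On the other hand, its conjectured analogue for $-\Delta$ in $\R^d$ was recently disproved by Becker and Yang \cite{BY}. The operator $H$ has infinitely many thresholds, and infinitely many open channels at every energy above $1$.

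We answer the question for all exponents \eqref{subcritical}. The deciding condition is
\begin{equation}\label{range}
p\le2\qquad\text{and}\qquad\frac1p+\frac1r\ge1.
\end{equation}
\emph{If \eqref{range} holds, the a.c.\ part of $H$ is unitarily equivalent to $H_0$ for every $V\in\cV_{p,r}$} (Theorems \ref{thm wave} and \ref{thm L2}). \emph{If it fails, $H$ has no a.c.\ spectrum for a dense $G_\delta$ set of $V\in\cV_{p,r}$} (Theorem \ref{thm singular}). For $p<2$ the equivalence is given by modified wave operators. We also remove the smallness assumption from the three-dimensional result of \cite{Cuenin} (Theorem \ref{thm LAP}).

Thus every $V\in L^2(\R^3)$ preserves the a.c.\ spectrum, and the exponent $2$ is optimal. Without the field, Cook's method gives preservation for $2\le p<3$. Theorem \ref{thm wave} also covers $|V|\le C\langle z\rangle^{-a}\langle x\rangle^{-b}$ with $a>1/2$, $b>0$ and $a+b/2>1$.

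The second condition in \eqref{range} has no counterpart for finitely many channels. It is the range of the Hausdorff--Young inequality for $L^p$ functions with values in the Schatten class $\fS_r$. To use it we must deal with WKB phases that are ordered exponentials of noncommuting Toeplitz operators. These phases also make the condition necessary. A weak transverse electric field sorts particles in space according to their velocity, and each velocity can then be reflected by a mirror tuned to it alone.

We write $a\lesssim b$ for $a\le Cb$, and indicate further dependences of $C$ by subscripts. Inner products are antilinear in the first entry, and $R(\zeta)=(H-\zeta)^{-1}$. Functions on $\R^3$ are viewed as functions of $z$ with values in $\fh=L^2(\R^2)$.

\section{Wave operators and limiting absorption principle for $p<2$}\label{sec wave}
Let $P_j$ be the eigenprojection of $H_{0,\perp}$ for $\lambda_j$, and $\fh_j=P_j\fh$. Its kernel has Gaussian decay off the diagonal and equals $1/2\pi$ on it. So $P_j$ maps $L^2$ to $L^q$ for $q\ge2$, and interpolation between $r=1$ and $r=\infty$ gives
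\begin{equation}\label{Schatten}
\|P_jV(\cdot,z)P_l\|_{\fS_r}\lesssim v(z).
\end{equation}
For $E>\lambda_j$ put $k_j=\sqrt{E-\lambda_j}$. A \emph{channel} is a pair $\alpha=(j,\pm)$, and we set $P_\alpha=P_j$, $k_\alpha=k_j$, $\xi_\alpha=\pm k_j$. Define unitary operators $U_\alpha(z,E)$ on $\fh_j$ by
\[
\partial_zU_\alpha=\I\Big(\xi_\alpha-\frac{P_\alpha V(\cdot,z)P_\alpha}{2\xi_\alpha}\Big)U_\alpha,\qquad U_\alpha(0,E)=1.
\]
Let $\mathcal L=\bigoplus_{(j,\pm)}L^2((\lambda_j,\infty);\fh_j)$. For $h\in\mathcal L$ with compact support avoiding the Landau levels, set
\[
(\mathcal Ih)(z)=\sum_\alpha\int(4\pi k_\alpha)^{-1/2}U_\alpha(z,E)h_\alpha(E)\rd E.
\]
If $V=0$, this is a spectral representation of $H_0$.

\begin{theorem}[Modified wave operators]\label{thm wave}
Let $V\in\cV_{p,r}$ with $p<2$ and $1/p+1/r\ge1$. Then the limits
\[
\Omega_\pm h=\lim_{t\to\pm\infty}\e^{\I tH}\mathcal I(\e^{-\I tE}h)
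\]
exist for all such $h$. They extend to unitary maps of $\mathcal L$ onto the a.c.\ subspace of $H$ which intertwine multiplication by $E$ with $H$.
\end{theorem}

The following notation is used in the rest of the paper. We fix a compact interval $J\subset(\lambda_m,\lambda_{m+1})$, on which all constants may depend, and let $E\in J$. Put
\[
P=\sum_{j\le m}P_j,\qquad Q=1-P,\qquad\fk=P\fh,\qquad K=\sum_{j\le m}k_jP_j.
\]
From now on channels have $j\le m$. Let $\cH^1$ be the form domain of $H_0$ and $\cH^{-1}$ its dual. The diamagnetic inequality and the inclusion $H^1(\R^3)\subset H^{1-1/r}(\R;H^{1/r}(\R^2))$ show, by \eqref{subcritical}, that $\cH^1\subset L^a_zL^{2r'}_x$ for $2\le a\le2p'$. H\"older's inequality now gives
\begin{gather}
\|Vw\|_{\cH^{-1}}\lesssim\|V\|_{p,r}\|w\|_{\cH^1},\label{form}\\
\|V\psi\|_{\cH^{-1}}\lesssim\|V\|_{p,r}\|\psi\|_{L^\infty(\R;\fk)},\qquad
\|PVw\|_{L^1(\R;\fk)}\lesssim\|V\|_{p,r}\|w\|_{\cH^1},\label{offdiag}
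\end{gather}
where \eqref{offdiag} uses $a=p'$ and so requires $p\le2$. These maps are compact, by Rellich's theorem and the density of $C_c^\infty$ in $\cV_{p,r}$. Finally, let $\gamma^2=\frac12\operatorname{dist}(J,\lambda_{m+1})$. If $\vartheta(z)>0$ is bounded and $|\vartheta'|\le\gamma\vartheta$, then
\begin{equation}\label{Agmon}
\|\vartheta w\|_{\cH^1}\lesssim\|\vartheta(H_0-E)w\|_{\cH^{-1}},\qquad w\in Q\cH^1,
\end{equation}
because $\re\langle\vartheta w,\vartheta(H_0-E)w\rangle=\langle\vartheta w,(H_0-E)\vartheta w\rangle-\|\vartheta'w\|^2\gtrsim\|\vartheta w\|_{\cH^1}^2$.

\subsection{WKB asymptotics in the open channels}
In the rest of this section $V$ is as in Theorem \ref{thm wave}, and constants may depend on $V$.

\begin{lemma}\label{lemma osc}
{\rm(a)} Let $\alpha=(j,\pm)$ and $h\in L^2(J;\fh_j)$. Then
\[
u_t(z)=\int_J\e^{-\I tE}U_\alpha(z,E)h(E)\rd E
\]
satisfies $\|u_t\|_{L^2(\R^3)}\lesssim\|h\|$, and $\|1_{\{\pm z<Z\}}u_t\|\to0$ as $t\to+\infty$ for every $Z$.

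{\rm(b)} If $\alpha\ne\beta$ and $I$ is a bounded interval, then, in operator norm,
\[
\int_J\Big\|\int_IU_\alpha^{-1}P_\alpha VP_\beta U_\beta\rd z\Big\|^2\rd E\lesssim\Big(\int_Iv^p\rd z\Big)^{2/p}.
\]
\end{lemma}

\begin{proof}
1. Let $\cU(z,y;E)$ be the propagator of an equation $\partial_z\cU=\I(\xi(E)+B(z,E))\cU$ in a Hilbert space. Suppose that the scalar $\xi$ and the bounded operator $B$ are analytic in $E$ near $J$ and selfadjoint for real $E$, that $\partial_E\xi\ne0$, and that $\|B\|+\|\partial_EB\|\lesssim v(z)$. If $\eta$ is small and has the sign of $(z-y)\partial_E\xi$, then
\[
\|\cU(z,y;E+\I\eta)\|\le\exp\Big(-2c_0|\eta||z-y|+C|\eta|\Big|\int_y^zv\Big|\Big)\lesssim\e^{-c_0|\eta||z-y|}
\]
with $c_0>0$, since $|\int_y^zv|\lesssim|z-y|^{1/p'}$. A function $\chi\in C_c^\infty$ supported near $J$ has an extension, supported close to the real axis, with $\bar\partial\tilde\chi=O(|\eta|)$. Stokes' formula in the appropriate half-plane yields
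\begin{equation}\label{kernel}
\Big\|\int\chi(E)\,\cU(z,y;E)\rd E\Big\|\lesssim\int_0^1\eta\,\e^{-c_0\eta|z-y|}\rd\eta\lesssim\langle z-y\rangle^{-2}.
\end{equation}
Take $\chi\ge1_J$. Expanding the square and applying Schur's test, we get
\begin{equation}\label{Bessel}
\int_J\Big\|\int\cU(z,0;E)^{-1}f(z)\rd z\Big\|^2\rd E\lesssim\int\|f(z)\|^2\rd z.
\end{equation}

2. The bound in (a) is dual to \eqref{Bessel} for $\cU(z,0;E)=U_\alpha(z,E)$. For the limit it therefore suffices to take $h=\chi(E)f$. If $\pm z\le0$, Step 1 uses the half-plane $\eta<0$, where $|\e^{-\I t(E+\I\eta)}|=\e^{-t|\eta|}$. As in \eqref{kernel} we find $\|u_t(z)\|\lesssim(t+|z|)^{-2}$. On bounded $z$-intervals we use the Riemann--Lebesgue lemma.

3. Step 1 also applies to $F\mapsto U_\alpha FU_\beta^{-1}$ on Hilbert--Schmidt operators. Here $\xi=\xi_\alpha-\xi_\beta$ and $2\partial_E\xi=\xi_\alpha^{-1}-\xi_\beta^{-1}\ne0$. So the map $F\mapsto\int U_\alpha^{-1}F(z)U_\beta\rd z$ is bounded from $L^2(\R;\fS_2)$ to $L^2(J;\fS_\infty)$. It is trivially bounded on $L^1(\R;\fS_\infty)$ as well, which settles $p=1$.

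For $p>1$ let $f=1_Iv/\|v\|_{L^p(I)}$ and $F=1_IP_\alpha VP_\beta/\|v\|_{L^p(I)}$. Since $r\le p'$, \eqref{Schatten} gives $\|F\|_{\fS_{p'}}\lesssim f$. Write $F=F_1+F_2$, where $F_2(z)$ contains the singular values that exceed $f(z)^p$. Then
\[
\|F_1\|\le f^p,\qquad\|F_2\|_{\fS_2}^2\lesssim f^{p(2-p')+p'}=f^p.
\]
As $\int f^p=1$, this proves (b).
\end{proof}

For a $\fk$-valued function $\psi$ we define amplitudes $c=(c_\alpha)=(c_+,c_-)\in\fk^2$ by
\[
\psi=\sum_\alpha k_\alpha^{-1/2}U_\alpha c_\alpha,\qquad\psi'=\sum_\alpha\I\xi_\alpha k_\alpha^{-1/2}U_\alpha c_\alpha.
\]
Then $\im\langle\psi,\psi'\rangle=\|c_+\|^2-\|c_-\|^2$, and $-\psi''+PV\psi-K^2\psi=f$ is equivalent to
\begin{equation}\label{system}
c'=Ac+\tilde f,\qquad\tilde f_\alpha=-\frac{k_\alpha^{1/2}}{2\I\xi_\alpha}U_\alpha^{-1}P_\alpha f,
\end{equation}
where $A_{\alpha\alpha}=0$ and $A_{\alpha\beta}=(k_\alpha/k_\beta)^{1/2}(2\I\xi_\alpha)^{-1}U_\alpha^{-1}P_\alpha VP_\beta U_\beta$ for $\alpha\neq\beta$. Let $C'=AC$, $C(0)=1$. We call $E$ \emph{regular} if $C(z)$ and $C(z)^{-1}$ converge in norm as $z\to\pm\infty$. Let $\cD_n$ be the partition of $\R$ into $2^n$ intervals of equal mass for the measure $(v^p+\e^{-|z|})\rd z$, and let $\Delta_I$ denote the increment over $I$.

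\begin{proposition}\label{prop WKB}
There is $\delta>0$ such that almost every $E\in J$ is regular and satisfies
\begin{equation}\label{increments}
\sum_{I\in\cD_n}\|\Delta_IC\|^2\lesssim_E2^{-\delta n}.
\end{equation}
\end{proposition}

\begin{proof}
We combine the adapted partitions of \cite{CK1} with variation norms, as in \cite{OSTTW}. Fix $s\in(p,2)$ and $0<\delta_1<1/p-1/s$. Let $[F]_I=\sup(\sum_i\|\Delta_{I_i}F\|^s)^{1/s}$, the supremum being over disjoint bounded subintervals of $I$. Put $\mathsf A(z)=\int_0^zA$ and $b_n^2=\sum\|\Delta_I\mathsf A\|^2$, summed over the bounded $I\in\cD_n$. Lemma \ref{lemma osc}(b) gives $\int_Jb_n^2\rd E\lesssim2^{n(1-2/p)}$. Hence $2^{n(1/s-1/2)}b_n\lesssim_E2^{-\delta_1n}$ for almost every $E$.

Up to a null set, a bounded subinterval of $I\in\cD_n$ is a disjoint union of at most two members of each $\cD_l$, $l\ge n$. By the inequalities of Minkowski and H\"older,
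\[
[\mathsf A]_I\le2\sum_{l\ge n}2^{l(1/s-1/2)}b_l\lesssim_E2^{-\delta_1n},\qquad I\in\cD_n.
\]
Since $s<2$, Young's inequality \cite{Young}, whose proof applies in any Banach algebra, gives $\|\int_a^bA(z)(C(z)-C(a))\rd z\|\lesssim[\mathsf A]_{[a,b]}[C]_{[a,b]}$. Therefore
\[
[C]_I\lesssim[\mathsf A]_I\big(\|C(z_0)\|+[C]_I\big)
\]
for bounded $I$ and $z_0\in I$. For large $n$ we can absorb the last term, and obtain $[C]_I\lesssim[\mathsf A]_I\|C(z_0)\|$ for all $I\in\cD_n$, including the unbounded ones. Thus $[C]_\R<\infty$, the limits exist, and $\|\Delta_IC\|\lesssim_E2^{-\delta_1n}$. This implies \eqref{increments} with $\delta=(2-s)\delta_1$. The same argument applies to $(C^{-1})'=-C^{-1}A$.
\end{proof}

\subsection{Generalized eigenfunctions and wave operators}
Set
\[
X=C_b(\R;\fk)\oplus Q\cH^1,\qquad Y=L^1(\R;\fk)\oplus Q\cH^{-1},\qquad W=V-PVP.
\]
By \eqref{form} and \eqref{offdiag}, $W:X\to Y$ is compact. For $u=\psi+w\in X$ and $g\in Y$, the equation $(H-E)u=g$ means
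\[
-\psi''+PV\psi-K^2\psi=P(g-Vw),\qquad(H_0-E)w=Q(g-Vu).
\]
The first right-hand side is integrable. So if $E$ is regular, the amplitudes of $\psi$ have limits, and we put
\[
u_\inn=(c_+(-\infty),c_-(+\infty)),\qquad u_\out=(c_+(+\infty),c_-(-\infty)).
\]
Integrate the derivative of $\im\langle\psi,\psi'\rangle$, and note that $\langle(H_0-E)w,w\rangle$ and $\langle Wu,u\rangle$ are real. This gives $\|u_\out\|^2-\|u_\inn\|^2=\im\langle g,u\rangle$ and, by polarization,
\begin{equation}\label{flux}
\langle u_\out,\tilde u_\out\rangle-\langle u_\inn,\tilde u_\inn\rangle=\frac1{2\I}\big(\langle g,\tilde u\rangle-\langle u,\tilde g\rangle\big).
\end{equation}

\begin{lemma}\label{lemma solve}
Let $E$ be regular and not an eigenvalue of $H$. For $g\in Y$, the equation $(H-E)u=g$ has a unique solution in $X$ with prescribed $u_\inn$, and it depends boundedly on the data. The same holds with $u_\out$ prescribed.
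\end{lemma}

\begin{proof}
1. The invertible operator $C(+\infty)C(-\infty)^{-1}$ preserves $\|c_+\|^2-\|c_-\|^2$, and hence so does its adjoint. Its two diagonal blocks and their adjoints are therefore bounded below by $1$. So the blocks are invertible, which proves the lemma for $H-W$. Let $G:Y\to X$ be the resulting solution operator with zero data. By the Fredholm alternative it remains to show that $1+GW$ is injective.

2. Let $u=\psi+w$ be in the kernel. By \eqref{flux}, $u_\inn=u_\out=0$. Hence $\|c(z)\|\lesssim_E\int_z^\infty\|PVw\|$. Put $\vartheta=\exp(\gamma\min\{(z-Z)_+,N\})$ and $\epsilon=\|1_{\{z>Z\}}V\|_{p,r}$. Since $\vartheta$ is nondecreasing, \eqref{form}--\eqref{Agmon} give
\[
\sup_{z>Z}\vartheta\|c\|\lesssim_E\epsilon\|\vartheta w\|_{\cH^1},\qquad
\|\vartheta w\|_{\cH^1}\lesssim\|u\|_X+\epsilon\sup_{z>Z}\vartheta\|c\|+\epsilon\|\vartheta w\|_{\cH^1}.
\]
Fix $Z$ large, let $N\to\infty$, and argue in the same way at $-\infty$. We see that $c$ decays exponentially and
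\begin{equation}\label{decay}
\|u\|_{\cH^1}\lesssim_E\|u\|_X.
\end{equation}
As $E$ is not an eigenvalue, $u=0$.
\end{proof}

For such $E$ define $\Gamma(E):Y\to\fk^2$ by $\Gamma(E)g=u_\out$, where $u_\inn=0$. Let $L^2_c$ consist of the $L^2$ functions with bounded support in $z$.

\begin{lemma}\label{lemma density}
For $E$ as in Lemma \ref{lemma solve} we have $\Gamma(E)L^2_c=\fk^2$ and
\[
\lim_{\eta\downarrow0}\im\langle\varphi,R(E+\I\eta)\varphi\rangle=\|\Gamma(E)\varphi\|^2,\qquad\varphi\in L_c^2.
\]
\end{lemma}

\begin{proof}
1. For large $Z$, the equation $(H-E)u=0$ has solutions on $\{z>Z\}$ with any prescribed $c(+\infty)$. Indeed, this is clear for $H-W$, and $1_{\{z>Z\}}W:X\to Y$ is small, so a Neumann series applies. If $c(+\infty)=(c_+,0)$ and $\chi(z)$ is a smooth step supported in $\{z>Z\}$, then $(H-E)\chi u$ lies in $L_c^2$ and is mapped to $(c_+,0)$ by $\Gamma(E)$. The same construction at $-\infty$ proves surjectivity.

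2. Let $(H-E)u=\varphi$, $u_\inn=0$. By Step 1 we can write $u=\sum_{j\le m}u_j$ on $\{z>Z\}$, where $u_j$ is a solution whose limit amplitudes vanish outside the channel $(j,+)$. (Choose $u_1,\dots,u_m$ and let $u_0$ be the remainder.) Let $\rho$ be smooth, with $\rho=0$ on $\{z\le Z+1\}$ and $\rho'=1$ for large $z$. Replace $u_j$ by $\theta_ju_j$, where $\theta_j=\e^{-\eta\rho/2k_j}$, and do the same near $-\infty$. Call the result $u^\eta\in\cH^1$. We have
\[
(H-E-\I\eta)\theta_ju_j=\eta\theta_j(k_j^{-1}\rho'u_j'-\I u_j)-\theta_j''u_j.
\]
Here $P(u_j'-\I k_ju_j)\to0$ as $z\to+\infty$, and $Qu_j$ and $Qu_j'$ are square integrable. Thus $\|(H-E-\I\eta)u^\eta-\varphi\|=o(\eta^{1/2})$, and so $\|R(E+\I\eta)\varphi-u^\eta\|=o(\eta^{-1/2})$. Finally, $\eta\|u^\eta\|^2\to\|u_\out\|^2$ and $\im\langle\varphi,R(E+\I\eta)\varphi\rangle=\eta\|R(E+\I\eta)\varphi\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm wave}]
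1. The objects above are obtained from continuous functions of $E$ by limits and inversions, so they are measurable in $E$. For $\varphi\in L_c^2$ and almost every $E>1$ put $(\cF\varphi)(E)=-\I\pi^{-1/2}\Gamma(E)\varphi$. Lemma \ref{lemma density} shows that
\[
\|1_\Delta(H)P_{\rm ac}\varphi\|^2=\int_\Delta\|\cF\varphi\|^2\rd E
\]
for all Borel sets $\Delta$. By polarization, $\cF$ extends to a partial isometry into $\mathcal L$ whose initial space is the a.c.\ subspace, and $\cF1_\Delta(H)=1_\Delta\cF$. If $h$ is orthogonal to its range, then for almost every $E$ we have $h(E)\perp\Gamma(E)\varphi$ for all $\varphi$ in a countable subset of $L_c^2$ that is dense in $Y$. Hence $h=0$, and $\cF$ is onto.

2. We prove that $\Omega_+=\cF^*$. The proof for $\Omega_-$ is the same with incoming and outgoing data interchanged. By Lemma \ref{lemma osc}(a) and density, we may assume that $h$ is bounded and supported in a subset of $J$ on which the constants in \eqref{increments} and Lemma \ref{lemma solve} and $\sup_z\|C^{\pm1}\|$ are bounded. Let $\Psi(E)\in X$ solve $(H-E)\Psi=0$ with $\Psi_\out=h(E)$, and let $c(z,E)$ be its amplitudes. By \eqref{flux}, $\langle h(E),\Gamma(E)\varphi\rangle=\frac\I2\langle\Psi(E),\varphi\rangle$. It follows that
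\begin{multline}\label{difference}
\e^{-\I tH}\cF^*h-\mathcal I(\e^{-\I tE}h)\\
=\frac1{\sqrt{4\pi}}\int_J\e^{-\I tE}\Big(Q\Psi+\sum_\alpha k_\alpha^{-1/2}U_\alpha(c_\alpha-h_\alpha)\Big)\rd E.
\end{multline}
The term with $Q\Psi$ tends to zero by the Riemann--Lebesgue lemma.

3. The amplitudes $c$ also satisfy \eqref{increments}, with a smaller $\delta$ and uniformly in $E$. Indeed, $c(z)=C(z)(c(0)+\int_0^zC^{-1}\tilde f)$ with $\|\tilde f\|\lesssim\|PVQ\Psi\|$. By \eqref{offdiag}, $\int_\R\|\tilde f\|\lesssim1$ and $\int_I\|\tilde f\|\lesssim2^{-n/p}$ for $I\in\cD_n$.

Let $\alpha=(j,+)$, and let $c^{(n)}(z)$ be the value of $c_\alpha$ at the right endpoint of the interval of $\cD_n$ containing $z$. On each interval of $\cD_{n+1}$, the difference $c^{(n)}-c^{(n+1)}$ is zero or equals the increment of $c_\alpha$ over the next interval. Apply Lemma \ref{lemma osc}(a) on each interval and add the squares. This shows that $c^{(n)}-c^{(n+1)}$ contributes $O(2^{-\delta n/2})$ to the norm of \eqref{difference}, uniformly in $t$. Since $c^{(n)}\to c_\alpha$ boundedly, it suffices to treat $c^{(n)}-h_\alpha$ for fixed $n$. This is a step function of $z$ that vanishes on the last interval. Its contribution tends to zero as $t\to+\infty$ by Lemma \ref{lemma osc}(a). For $\alpha=(j,-)$ we use left endpoints.
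\end{proof}

\subsection{Limiting absorption principle}
The next theorem applies to every potential in $\cV_{1,r}\cap\cV_{r,r}$ with $r>3/2$. One takes $p=1$ if $r>2$, and $p$ slightly less than $r$ otherwise.

\begin{theorem}[Large integrable potentials]\label{thm LAP}
Let $V$ be as in Theorem \ref{thm wave} and assume that $v\in L^1$. Then the ordinary wave operators exist and are complete, and $H$ has no singular continuous spectrum. Each $J$ contains finitely many eigenvalues, counted with multiplicity. If it contains none, then
\[
\sup_{E\in J,\ 0<|\eta|\le1}\|R(E+\I\eta)\|_{Y\to X}<\infty.
\]
\end{theorem}

\begin{proof}
1. Replace $U_\alpha$ by $\e^{\I\xi_\alpha z}$ throughout. Then $A$ acquires diagonal entries, but $\|A\|\lesssim v\in L^1$. So Proposition \ref{prop WKB} holds uniformly for all $E\in J$, with $v$ in place of $v^p$ in the definition of $\cD_n$. The preceding proof then gives the ordinary wave operators.

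Suppose that $u_n$ are infinitely many orthonormal eigenfunctions with eigenvalues $E_n\in J$. They tend weakly to zero in $\cH^1\subset X$ and satisfy $u_n=-G(E_n)Wu_n$. Hence $\|u_n\|_X\to0$. This contradicts \eqref{decay}, which is now uniform in $E$.

2. Multiplication by $|V|^{1/2}$ maps $X\to L^2$ and $L^2\to Y$, with squared norms $\lesssim\|V\|_{1,r}+\|V\|_{p,r}$. The free resolvent $R_0(E+\I\eta):Y\to X$ is uniformly bounded. Let $V^{1/2}=|V|^{1/2}\operatorname{sgn}V$. Approximating the outer factors by test functions, we see that $V^{1/2}R_0|V|^{1/2}$ is compact and norm continuous up to $\eta=\pm0$. By Lemma \ref{lemma solve} and selfadjointness, $-1$ is never an eigenvalue of it. The bound follows from
\[
R=R_0-R_0|V|^{1/2}(1+V^{1/2}R_0|V|^{1/2})^{-1}V^{1/2}R_0,
\]
and it excludes singular continuous spectrum.
\end{proof}

For compactly supported potentials we shall always use the plane wave amplitudes of Step 1, so that $Pu=K^{-1/2}(\e^{\I Kz}c_++\e^{-\I Kz}c_-)$.

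\section{Absolutely continuous spectrum for $p=2$}

\begin{theorem}[Square integrable potentials]\label{thm L2}
Let $V\in\cV_{2,r}$ with $4/3<r\le2$. Then the a.c.\ part of $H$ is unitarily equivalent to $H_0$.
\end{theorem}

We recall Birman's theorem \cite[Theorem XI.10]{RS}. Selfadjoint operators $H_1,H_2$ with the same domain have unitarily equivalent a.c.\ parts if $1_\Delta(H_1)(H_1-H_2)1_\Delta(H_2)\in\fS_1$ for all bounded intervals $\Delta$. By \eqref{subcritical} and H\"older's inequality, every $V\in\cV_{p,r}$ is in the Kato class. So $\e^{-H}$ maps $L^2$ to $L^\infty$ \cite{Semigroups}, and $\chi1_\Delta(H)\in\fS_2$ for $\chi\in C_c^\infty(\R^3)$. Consequently, for all exponents \eqref{subcritical},
\begin{equation}\label{KB}
H_{\rm ac}\text{ and }(H+V_0)_{\rm ac}\text{ are unitarily equivalent for real }V_0\in C_c^\infty(\R^3).
\end{equation}

Let $V\in C_c^\infty$ and let $E$ not be an eigenvalue. For $c\in\fk$ let $\Psi_c$ solve $(H-E)\Psi_c=0$ with incoming data $(c,0)$. The transmission operator is defined by $T(E)c=c_+(+\infty)$. It is a contraction by \eqref{flux}.

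\begin{proposition}\label{prop entropy}
Let $J'$ be a compact subset of the interior of $J$. If $V\in C_c^\infty$ and $\epsilon=\|V\|_{2,r}$ is small enough, depending on $J$ and $r$, then
\[
\int_{J'}\log\|T(E)^{-1}\|\rd E\lesssim_{J'}1,
\]
with a constant independent of $V$.
\end{proposition}

\begin{proof}
We use a local trace inequality in the manner of Killip \cite{Killip}. The closed channels are controlled by a second determinant. It is estimated by conjugation with $\e^{\gamma z}$, as in the Carleman inequality of \cite{Cuenin}. For properties of determinants see \cite{Trace}.

1. Let $\triangle$ be the closed triangle in the upper half-plane with base $J$ and base angles $\pi/4$. For $\zeta\in\triangle$ the operator $R_Q=(Q(H-\zeta)Q)^{-1}Q$ is uniformly bounded from $\cH^{-1}$ to $\cH^1$, by \eqref{form}. Put
\[
\mathcal N=PVR_QVP,\qquad\Ve=PVP-\mathcal N,\qquad\jd=(1-\partial_z^2)^{1/2}.
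\]
For fixed $z$, Sobolev's inequality in the plane gives
\[
\|H_{0,\perp}^{-1/2}VP\|_{\fS_2}\le\|H_{0,\perp}^{-1/2}|V|^{1-r/2}\|\,\||V|^{r/2}P\|_{\fS_2}\lesssim v(z).
\]
Hence $\|H_{0,\perp}^{-1/2}VP\jd^{-1}\|_{\fS_2}\lesssim\epsilon$ on $L^2(\R^3)$, and
\begin{equation}\label{ideal}
\|\jd^{-1}\Ve\jd^{-1}\|_{\fS_2}\lesssim\epsilon,\qquad\|\jd^{-1}\mathcal N\jd^{-1}\|_{\fS_1}\lesssim\epsilon^2.
\end{equation}

2. We work in $L^2([-Z,Z];\fk)$, where $V=0$ for $|z|\ge Z$. Let $G_0$ have the kernel $\frac\I2K^{-1}\e^{\I K|z-y|}$, with $K=K(\zeta)$. Let $G_1=G_0-\Phi_+\Phi_-$, where
\[
\Phi_+c=K^{-1/2}\e^{\I Kz}c,\qquad\Phi_-f=\frac\I2K^{-1/2}\int\e^{-\I Ky}f(y)\rd y.
\]
The kernel of $G_1$ is $K^{-1}\sin(K(z-y))1_{\{z<y\}}$. The scalar kernels involved are trace class on $[-Z,Z]$, and $P\chi\in\fS_1(\fh)$ for $\chi\in C_c(\R^2)$. So we can define
\[
d_l(\zeta)=\det(1+G_l\Ve)\,\e^{-\tr G_lPVP}={\det}_2(1+G_l\Ve)\,\e^{-\tr G_l\mathcal N},\qquad l=0,1.
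\]
These functions are analytic in a neighbourhood of $\triangle$. On $J$, the trace $\tr G_0PVP=\sum_j\frac\I{4\pi k_j}\int V$ is imaginary and $\tr G_1PVP=0$. Off the eigenvalues, $1+G_0\Ve$ is invertible by Lemma \ref{lemma solve}, and $P\Psi_c=(1+G_0\Ve)^{-1}\Phi_+c$. Thus
\[
T=1-\Phi_-\Ve(1+G_0\Ve)^{-1}\Phi_+,
\]
and the identity $\det(1-AB)=\det(1-BA)$ yields
\begin{equation}\label{ratio}
|d_1(E)|=|\det T(E)|\,|d_0(E)|.
\end{equation}

3. For $E\in J$, the operator $\e^{\gamma z}G_1\e^{-\gamma z}$ is the restriction of the Fourier multiplier $((\xi+\I\gamma)^2-K^2)^{-1}=O(\langle\xi\rangle^{-2})$. Moreover \eqref{ideal} is stable under this conjugation, by \eqref{form} and \eqref{Agmon} with $\vartheta=\e^{\gamma\min\{z,Z\}}$. Conjugating also by $\jd$, we obtain $d_1=1+O(\epsilon^2)$, so $|d_1|\ge1/2$. Since $T$ is a contraction, \eqref{ratio} gives
\begin{equation}\label{Tbound}
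1\le\|T(E)^{-1}\|\le|\det T(E)|^{-1}\le2|d_0(E)|.
\end{equation}
By continuity, $2|d_0|\ge1$ on all of $J$.

4. Let $\eta=\im\zeta>0$, and regard $G_0$ as the free resolvent on $L^2(\R;\fk)$. Put
\[
B=\jd G_0\Ve\jd^{-1},\qquad\tilde B=\jd PR(\zeta)P\Ve\jd^{-1}.
\]
Both have Hilbert--Schmidt norm $O(\epsilon/\eta)$ by \eqref{ideal}, and $|\tr G_0\mathcal N|\lesssim\epsilon^2/\eta$. The Schur complement formula gives $(1+B)(1-\tilde B)=1$, whence
\[
{\det}_2(1+B)\,{\det}_2(1-\tilde B)=\e^{-\tr B\tilde B}.
\]
Using $|{\det}_2(1+B)|\le\exp(\frac12\|B\|_{\fS_2}^2)$ for both factors, we get $|\log|d_0(\zeta)||\lesssim\eta^{-2}$.

Thus $\log(2|d_0|)$ is continuous on $\triangle$, harmonic inside and nonnegative on $J$. The harmonic measure of a fixed interior point has density $O(\eta^3)$ on the two upper sides, because the base angles are $\pi/4$. Its density is bounded below on $J'$. Hence $\int_{J'}\log(2|d_0|)\rd E\lesssim1$, and \eqref{Tbound} completes the proof.
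\end{proof}

\begin{proof}[Proof of Theorem \ref{thm L2}]
It suffices to show that the a.c.\ multiplicity is infinite almost everywhere near each interior point $E_0$ of $J$. By \eqref{KB} we may take $\epsilon=\|V\|_{2,r}$ as small as we wish.

1. Suppose first that $V\in C_c^\infty$, and write $\Psi_c=\psi+w$. Let
\[
\psi_0=K^{-1/2}(\e^{\I Kz}a+\e^{-\I Kz}b)
\]
have the same Cauchy data as $\psi$ at $z=0$. Then $\psi-\psi_0=\int_0^zK^{-1}\sin(K(z-y))PV\Psi_c\rd y$. Take $\vartheta=\e^{-\gamma|z|}$ and use $\int\e^{-\gamma|z-y|}v(y)\rd y\lesssim\epsilon$ together with \eqref{form}--\eqref{Agmon}. This bounds the left side of the next inequality by $C\epsilon\|\vartheta\Psi_c\|_X$, and absorption gives
\begin{equation}\label{center}
\sup_z\vartheta\big(\|\psi-\psi_0\|+\|\psi'-\psi_0'\|\big)+\|\vartheta w\|_{\cH^1}\lesssim\epsilon(\|a\|+\|b\|).
\end{equation}
The current $\im\langle\Psi_c(z),\Psi_c'(z)\rangle$ is constant and equals $\|Tc\|^2$. Averaging it over $[0,1]$ gives $\|Tc\|^2=\|a\|^2-\|b\|^2+O(\epsilon)(\|a\|^2+\|b\|^2)$. Therefore
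\begin{equation}\label{cone}
\|b\|\le2\|a\|,\qquad\|Tc\|\le2\|a\|.
\end{equation}
The map $c\mapsto a=c-\frac\I2\int_{-\infty}^0K^{-1/2}\e^{-\I Ky}PV\Psi_c\rd y$ is a compact perturbation of the identity. It is injective by \eqref{center} and \eqref{cone}, hence onto.

2. Choose $\chi_j\in C_c^\infty(0,1)$ such that $\int\bar\chi_j\e^{\I k_jz}=k_j^{1/2}$ and $\int\bar\chi_j\e^{-\I k_jz}=0$ at $E=E_0$. For $a\in\fk$ put $\varphi_a=\sum_j\chi_jP_ja$, and let $c$ correspond to $a$ as in Step 1. If $\epsilon$ is small and $E$ lies in a small neighbourhood $J'$ of $E_0$, independent of $V$, then \eqref{center} and \eqref{cone} give $|\langle\Psi_c,\varphi_a\rangle|\ge\frac12\|a\|^2$. By \eqref{flux},
\[
\|\Gamma(E)\varphi_a\|\ge\frac{|\langle\Psi_c,\varphi_a\rangle|}{2\|c\|}\ge\frac{\|a\|}{8\|T(E)^{-1}\|}.
\]

3. For general $V$, take $V_n\in C_c^\infty$ with $V_n\to V$ in $\cV_{2,r}$. A subsequence of $\theta_n=\|T_n^{-1}\|^{-2}$ has a weak-$*$ limit $\theta$ in $L^\infty(J')$. Proposition \ref{prop entropy} gives $|\{\theta_n<s\}|\lesssim1/\log(1/s)$ for $0<s<1$, so $\theta>0$ almost everywhere. Spectral measures converge weakly by \eqref{form}. By Lemma \ref{lemma density} and Step 2, the spectral measure of $\varphi_a$ for $H$ therefore dominates $(64\pi)^{-1}\|a\|^2\theta\rd E$ on $J'$, for every $a\in\fk$. So for any orthonormal $a_1,\dots,a_N$, the matrix of a.c.\ densities of $\varphi_{a_1},\dots,\varphi_{a_N}$ is positive definite almost everywhere on $J'$. Since $\dim\fk=\infty$, the theorem follows.
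\end{proof}

\section{Singular spectrum for the remaining exponents}

\begin{theorem}[Sharpness]\label{thm singular}
Assume that $p>2$ or $1/p+1/r<1$. Then the potentials for which $H$ has no a.c.\ spectrum form a dense $G_\delta$ set in $\cV_{p,r}$.
\end{theorem}

The Baire argument follows Simon \cite{Wonderland}. For $1/p+1/r<1$ we enclose a given potential between two velocity filters and two mirrors. A weak potential that steers waves onto small reflectors also appears in \cite{BY}. There the waves are focused in angle, whereas here they are separated by energy.

Let $\ell,\Lambda,\rho,\beta$ be large parameters and $D=\ell\log\ell$. Fix $\sigma\in C^\infty(\R)$ increasing from $0$ to $1$, with $\sigma'$ supported in $(0,1)$. Fix $\kappa$ with $\kappa<k_j(E)<1/\kappa$ for $j\le m$ and $E\in J$. The \emph{filter} is
\[
F(x,z)=\Lambda^{-1}\sigma'(z/\Lambda)F_\perp(x),\qquad F_\perp(x)=-2Dx_21_{\{|x|\le\rho\}}.
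\]
The \emph{mirror} is
\[
M(x,z)=-\frac{4\beta\nu(x)}\ell\sin(2\nu(x)z),\qquad\nu(x)=\frac D{|x_1|},
\]
on the set $\{0\le z\le\ell,\ \kappa\le\nu(x)\le1/\kappa,\ |x_2|\le\log\ell\}$, and zero elsewhere. Neither depends on $E$, and
\begin{equation}\label{cost}
\|F\|_{p,r}\lesssim_{\ell,\rho}\Lambda^{\frac1p-1},\qquad\|M\|_{p,r}\lesssim\beta\,\ell^{\frac1p+\frac1r-1}(\log\ell)^{\frac2r}.
\end{equation}
The operator $\Pi=-\I\partial_1-x_2/2$ commutes with $H_{0,\perp}$ and generates the magnetic translations $\e^{-\I s\Pi}f(x)=\e^{\I sx_2/2}f(x_1-s,x_2)$. For fixed $E$ we put
\[
\tau=\sum_{j\le m}\e^{-\I(D/k_j)\Pi}P_j.
\]
The amplitudes $(c_+,c_-)$ of a solution are constant on each side of the potential.

\begin{lemma}\label{lemma devices}
The following holds uniformly for $a,b$ in compact subsets of $\fk$.

{\rm(a)} The equation $(H_0\pm F-E)u=0$ has a solution in $X$ with amplitudes $(a,\tau^{\pm1}b)+o(1)$ on the left and $(\tau^{\pm1}a,b)+o(1)$ on the right, as first $\Lambda\to\infty$ and then $\rho\to\infty$.

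{\rm(b)} For either sign, $(H_0+M-E)u=0$ has a solution in $X$ with amplitudes $(\tau^{\pm1}a,-\tau^{\pm1}a)+o(1)$ on the left and $O(\e^{-\beta}\|a\|)+o(1)$ on the right, as $\ell\to\infty$.

For fixed parameters the solutions depend linearly and boundedly on $a,b$.
\end{lemma}

\begin{proof}
1. We first show how to correct approximate solutions. Let a potential $V_1$ and a function $g$ be supported in $\{0\le z\le l\}$, with $|V_1|\le C_0/l$ and $l$ large. Then $(H_0+V_1-E)u=g$ has a solution in $X$ with amplitudes $\lesssim_{C_0}\|g\|_{L^1(\R;\fh)}$. To see this, let $G$ be the right inverse of $H_0-E$ that is the forward Volterra operator on the range of $P$ and the resolvent on the range of $Q$. Its kernel satisfies $\|G(z,y)\|\lesssim1_{\{y<z\}}+\e^{-\gamma|z-y|}$. In the norm $\sup_{[0,l]}\e^{-Nz/l}\|u(z)\|$ we have $\|GV_1\|\lesssim C_0(N^{-1}+l^{-1})$ if $l\ge2N/\gamma$. So $u=G(g-V_1u)$ is solved by iteration when $N$ is large.

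2. For (a) we treat $+F$. Let $f\in\fh_j$, $\xi=\pm k_j$ and $f(s)=\exp(-\I\sigma(s)P_jF_\perp P_j/2\xi)f$. With $s=z/\Lambda$ put
\[
u=\e^{\I\xi z}\Big(f(s)-\Lambda^{-1}\sigma'(s)(H_{0,\perp}-\lambda_j)^{-1}(1-P_j)F_\perp f(s)\Big).
\]
The terms of order $\Lambda^{-1}$ in $(H_0+F-E)u$ cancel. The rest is $O(\Lambda^{-2})$ on $[0,\Lambda]$, so Step 1 removes it at a cost $O(\Lambda^{-1})$. A wave travelling in either direction is thus multiplied by $\exp(-\I P_jF_\perp P_j/2k_j)$, up to this error.

Now $x_2+\Pi=-\I\partial_1+x_2/2$ maps Schwartz functions in $\fh_j$ into $\fh_{j-1}\oplus\fh_{j+1}$. Hence $P_jF_\perp P_j\to2D\Pi$ on these functions as $\rho\to\infty$. They form a core for $\Pi$ in $\fh_j$, so the exponentials converge strongly to $\tau$.

3. For (b) let $a\in\fh_j$ and $k=k_j$. On $[0,\ell]$ consider the function of Wigner--von Neumann type
\[
y(z)=\sin(kz)\exp\Big(-\frac{2\beta}\ell\int_0^z\sin^2(kt)\rd t\Big).
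\]
It satisfies $-y''+qy-k^2y=O(\beta^2\ell^{-2})$ with $q=-4\beta k\ell^{-1}\sin(2kz)$. Continue it as a free solution on both sides. Then $y=\sin(kz)$ on the left, and $|y|+|y'|\lesssim\e^{-\beta}$ on the right if $\ell\ge\beta$.

The modulus of $\tau^{\pm1}a$ is the translate of $|a|$ by $(\pm D/k,0)$. Within a fixed distance $R$ of that point we have $\nu=k+O(R/D)$, and so $\ell|M-q|\lesssim\beta R/\log\ell$ for large $\ell$. Everywhere, $\ell|M-q|\lesssim\beta$. Hence $(H_0+M-E)(y\tau^{\pm1}a)\to0$ in $L^1(\R;\fh)$, uniformly for $a$ in compact sets. We multiply by $2\I k^{-1/2}$ and apply Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm singular}]
1. For $\varphi\in C_c^\infty(\R^3)$ and $n\in\N$, let $\mathcal O(\varphi,J,n)$ be the set of $V\in\cV_{p,r}$ such that
\[
\int_J\min\{1,\im\langle\varphi,R(E+\I\eta)\varphi\rangle\}\rd E<\frac1n\quad\text{for some }\eta\in(0,1/n).
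\]
It is open by \eqref{form}. As $\eta\downarrow0$, the imaginary part converges almost everywhere to $\pi$ times the a.c.\ density of $\varphi$. So the set in the theorem is the intersection of the $\mathcal O(\varphi,J,n)$ over all $n$, a countable dense set of $\varphi$, and all $J$ with rational endpoints. It remains to approximate a given real $V_0\in C_c^\infty$ by elements of $\mathcal O(\varphi,J,n)$.

2. Let $p>2$ and $1/p<s<1/2$. By \cite{KU} there is a real $q$ with $|q(z)|\lesssim\langle z\rangle^{-s}$ such that $-\partial_z^2+q$ has no a.c.\ spectrum. Then $H_0+q$ has none either. Put
\[
V_1=q(z)1_{\{|z|>Z,\ |x|\le\log|z|\}}.
\]
Its norm tends to zero as $Z\to\infty$, and it commutes with rotations about the $z$-axis. In a sector of fixed angular momentum, $P_j$ vanishes or projects onto a single polynomial times a Gaussian. There $\|(V_1-q)(\cdot,z)P_j\|\lesssim\langle z\rangle^{-2}$, so $(V_1-q)P_j(1-\partial_z^2)^{-1}\in\fS_1$. A spectral projection of $H_0+q$ for a bounded interval involves only finitely many $j$. Birman's theorem, applied in each sector, shows that $H_0+V_1$ has no a.c.\ spectrum. By \eqref{KB}, neither has $H_0+V_0+V_1$.

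3. From now on let $1/p+1/r<1$. For $L\in[L_0,2L_0]$ and $Z=2L+\Lambda$ set
\[
V=V_0+F(x,z-L)-F(x,z+L+\Lambda)+M(x,z-Z)+M(x,-z-Z),
\]
and $\eta=\e^{-\beta}/L$. We let $L_0,\Lambda,\rho,\ell,\beta$ tend to infinity through the integers, in this order. By \eqref{cost}, $V\to V_0$ in $\cV_{p,r}$. We claim that for almost every $E\in J$ the iterated upper limit of
\begin{equation}\label{average}
\frac1{L_0}\int_{L_0}^{2L_0}\min\{1,\im\langle\varphi,R(E+\I\eta)\varphi\rangle\}\rd L
\end{equation}
is zero. By Fatou's lemma the same then holds after integration over $J$. This gives $V\in\mathcal O(\varphi,J,n)$ for suitable parameters and proves the theorem.

We may assume that $E$ is not an eigenvalue of $H_0+V_0$ and that $k_0,\dots,k_m$ are rationally independent. Indeed, the $k_j$ are linearly independent analytic functions of $E$, so this excludes a countable set.

4. The solutions of $(H_0+V_0-E)u=\varphi$ satisfy $u_\out=Su_\inn+\Gamma\varphi$, where $S$ and $\Gamma$ refer to $V_0$. Integrating \eqref{system} shows that $S-1$ is compact. Put $\Phi=-\e^{2\I KZ}$. Then $\Phi^2=\Theta(\theta):=\sum_j\e^{\I\theta_j}P_j$ with $\theta_j=4k_jZ$.

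For each $\theta\in\mathbb T^{m+1}$ the operator $S\Theta$ is a compact perturbation of an operator with finite spectrum, so its spectrum is countable. Applying this along the circles $\theta+s(1,\dots,1)$, we see that $1-S\Theta$ is invertible on an open subset of $\mathbb T^{m+1}$ of full measure. Given $\delta>0$, choose a compact subset $\mathcal K$ of this set whose interior has normalized measure greater than $1-\delta$. By Weyl's equidistribution theorem, $\theta\in\mathcal K$ for a proportion at least $1-\delta$ of the $L\in[L_0,2L_0]$ when $L_0$ is large. For these $L$ define $y=(y_+,y_-)\in\fk^2$ by
\begin{equation}\label{roundtrip}
y=S\Phi^2y+\Gamma\varphi.
\end{equation}
The vectors $y$ lie in a compact set that does not depend on the five parameters. Let $N$ be a bound for their norms.

5. The five pieces of $V$ are separated by four gaps of length $L+O(1)$. From left to right, we assign to them the amplitudes
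\[
\begin{array}{c|c}
c_+&c_-\\\hline
\Phi^2\tau y_++\Phi\tau^{-1}y_-&\Phi\tau y_++\tau^{-1}y_-\\
\Phi^2y_++\Phi\tau^{-2}y_-&\Phi\tau^2y_++y_-\\
y_++\Phi\tau^{-2}y_-&\Phi\tau^2y_++\Phi^2y_-\\
\tau y_++\Phi\tau^{-1}y_-&\Phi\tau y_++\Phi^2\tau^{-1}y_-
\end{array}
\]
Each piece admits an exact solution with these amplitudes in its adjacent gaps, up to errors $o(1)$ that vanish in the iterated limit for fixed $\beta$. To check this, note that a translation in $z$ multiplies amplitudes by operators $\Theta(\theta')$. These commute with $\tau$, and the orbit of a compact set under them is compact.

For the filters, compare rows one and two, and rows three and four, with Lemma \ref{lemma devices}(a). For the mirrors, Lemma \ref{lemma devices}(b) applies because $c_+=\Phi c_-$ in the first row and $c_-=\Phi c_+$ in the last. The amplitudes beyond the mirrors are $O(N\e^{-\beta})+o(1)$. At $V_0$ the table prescribes incoming data $\Phi^2y+y'$ and outgoing data $y+y'$, where $y'=(\Phi\tau^{-2}y_-,\Phi\tau^2y_+)$. By \eqref{roundtrip}, the solution with source $\varphi$ and these incoming data has the error $(S-1)y'$. This is $o(1)$, since $\tau^{\pm2}\to0$ weakly as $\ell\to\infty$.

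6. Glue the five solutions $u_i$ into $u=\sum\chi_i(z)u_i$. The cutoffs vary on the scale $L$ within the gaps, where they sum to one, and decrease to zero on the same scale beyond the mirrors. Then
\[
(H-E)u=\varphi+g,\qquad g=-\sum_i(2\chi_i'u_i'+\chi_i''u_i).
\]
The $Qu_i$ are bounded in $\cH^1$ independently of $L$. In each gap, $Pg$ involves only the difference of two neighbouring solutions. Therefore
\[
L^{-1}\|u\|^2\lesssim N^2+o(1),\qquad L\|g\|^2\lesssim N^2\e^{-2\beta}+o(1).
\]
Since $\|R(E+\I\eta)\varphi\|\le\|u\|+\|g\|/\eta$, we conclude that
\[
\im\langle\varphi,R(E+\I\eta)\varphi\rangle\le2\eta\|u\|^2+2\eta^{-1}\|g\|^2\lesssim N^2\e^{-\beta}+o(1).
\]
As $N$ does not depend on $\beta$, the iterated upper limit of \eqref{average} is at most $\delta$. Since $\delta$ was arbitrary, the claim follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AHS} J. Avron, I. Herbst and B. Simon, \emph{Schr\"odinger operators with magnetic fields. I. General interactions}, Duke Math. J. 45 (1978), 847--883.
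\bibitem{BY} S. Becker and M. Yang, \emph{Lenses make many points: pure point spectrum disproves Simon's $L^2$-conjecture}, arXiv:2610.31637.
\bibitem{CK1} M. Christ and A. Kiselev, \emph{WKB asymptotic behavior of almost all generalized eigenfunctions for one-dimensional Schr\"odinger operators with slowly decaying potentials}, J. Funct. Anal. 179 (2001), 426--447.
\bibitem{CK2} M. Christ and A. Kiselev, \emph{Scattering and wave operators for one-dimensional Schr\"odinger operators with slowly decaying nonsmooth potentials}, Geom. Funct. Anal. 12 (2002), 1174--1234.
\bibitem{Cuenin} J.-C. Cuenin, \emph{Sharp spectral estimates for the perturbed Landau Hamiltonian with $L^p$ potentials}, Integral Equations Operator Theory 88 (2017), 127--141.
\bibitem{DK} P. Deift and R. Killip, \emph{On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials}, Comm. Math. Phys. 203 (1999), 341--347.
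\bibitem{Denisov} S. A. Denisov, \emph{On the preservation of absolutely continuous spectrum for Schr\"odinger operators}, arXiv:math-ph/0501046.
\bibitem{GL} C. G\'erard and I. \L aba, \emph{Multiparticle quantum scattering in constant magnetic fields}, Amer. Math. Soc., 2002.
\bibitem{Killip} R. Killip, \emph{Perturbations of one-dimensional Schr\"odinger operators preserving the absolutely continuous spectrum}, Int. Math. Res. Not. (2002), 2029--2061.
\bibitem{KU} S. Kotani and N. Ushiroya, \emph{One-dimensional Schr\"odinger operators with random decaying potentials}, Comm. Math. Phys. 115 (1988), 247--266.
\bibitem{Laba} I. \L aba, \emph{Long-range one-particle scattering in a homogeneous magnetic field}, Duke Math. J. 70 (1993), 283--303.
\bibitem{MV} S. Molchanov and B. Vainberg, \emph{Schr\"odinger operators with matrix potentials. Transition from the absolutely continuous to the singular spectrum}, arXiv:math-ph/0308012.
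\bibitem{OSTTW} R. Oberlin, A. Seeger, T. Tao, C. Thiele and J. Wright, \emph{A variation norm Carleson theorem}, J. Eur. Math. Soc. 14 (2012), 421--464.
\bibitem{RS} M. Reed and B. Simon, \emph{Methods of modern mathematical physics. III. Scattering theory}, Academic Press, 1979.
\bibitem{Semigroups} B. Simon, \emph{Schr\"odinger semigroups}, Bull. Amer. Math. Soc. 7 (1982), 447--526.
\bibitem{Wonderland} B. Simon, \emph{Operators with singular continuous spectrum. I. General operators}, Ann. of Math. 141 (1995), 131--145.
\bibitem{Trace} B. Simon, \emph{Trace ideals and their applications}, second edition, Amer. Math. Soc., 2005.
\bibitem{Young} L. C. Young, \emph{An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. 67 (1936), 251--282.
\end{thebibliography}

\end{document}
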